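\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{L--space knots with bridge index three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krishna and Morton conjectured that the bridge index of an L--space knot equals its braid index.
We prove this for bridge index $3$.
Thus the $3$-bridge L--space knots are exactly the positive twisted torus knots on three strands which contain a full twist.
It follows that no asymmetric L--space knot has bridge index $3$, which settles a problem left open by Himeno and Teragaito,
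and that the Berge conjecture holds for all $3$-bridge knots.
The braid axis is found as a closed Reeb orbit, by filling bridge spheres with holomorphic discs.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An \textit{L--space knot\/} is a knot in $S^3$ on which some positive Dehn surgery produces an L--space.
These knots have been classified within a few families.
Those with bridge index $2$ are the torus knots $T(2,2g+1)$ \cite{OS}.
Baker and Moore \cite{BM} treated Montesinos knots, and Lee and Vafaee \cite{LV} treated closed $3$-braids.
All of these examples are strongly invertible.
On the other hand, Baker and Luecke \cite{BL} discovered L--space knots which are \textit{asymmetric\/}, meaning that the complement has trivial symmetry group.
Such knots exist with bridge index $4$ by Baker and Teragaito \cite{BT}, and with any larger bridge index by Himeno and Teragaito \cite{HT}.
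Whether bridge index $3$ occurs is left open in \cite{HT}.

Behind this problem is the conjecture of Krishna and Morton \cite[Conjecture 1.7]{KM} that the bridge index and the braid index of an L--space knot are equal.
The equality is known for closures of positive braids containing a full twist \cite{KM,H}.
There one starts from a braid, and bounds the bridge index from below by the inequality of Juh\'asz, Miller and Zemke \cite{JMZ}.
In this paper, we start from a bridge position and produce a braid.

\begin{theorem}\label{thm:main}
An L--space knot with bridge index $3$ has braid index $3$.
Consequently, the L--space knots with bridge index $3$ are exactly the closures of the $3$-braids
\begin{equation}\label{eq:braid}
(\sigma_1\sigma_2)^q\,\sigma_1^{2m},\qquad q\ge 4,\quad \gcd(q,3)=1,\quad m\ge 0.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{itemize}
\item[(1)] There is an asymmetric L--space knot with bridge index $b$ if and only if $b\ge 4$.
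\item[(2)] The Krishna--Morton conjecture holds for L--space knots with bridge index at most $3$, and for those with braid index at most $4$.
\item[(3)] The Berge conjecture holds for $3$-bridge knots. That is, a $3$-bridge knot with a non-trivial lens space surgery is doubly primitive.
\end{itemize}
\end{corollary}

\begin{proof}
The closures of (\ref{eq:braid}) are $(1,1)$-knots \cite{V}.
Hence they have tunnel number one and are strongly invertible, as are the knots $T(2,2g+1)$.
Together with \cite{BT,HT}, this gives (1).
The first part of (2) follows from Theorem \ref{thm:main} and \cite{OS}.
It implies the second part, because the bridge index never exceeds the braid index.
A knot as in (3) is an L--space knot up to mirror image, so it has tunnel number one.
Li, Moriah and Pinsky \cite{LMP} proved that a tunnel number one knot with a non-trivial lens space surgery is doubly primitive.
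\end{proof}

A \textit{Conway sphere\/} for a knot is a sphere meeting it transversely in four points.
It is \textit{essential\/} if the four-punctured sphere is incompressible in the knot exterior.
Lidman, Moore and Zibrowius \cite{LMZ} showed that L--space knots have no essential Conway sphere.
We deduce Theorem \ref{thm:main} from their result and the following statement, which does not involve Floer homology.

\begin{theorem}\label{thm:fpf}
Let $K$ be a hyperbolic fibered knot of genus $g\ge 3$ whose open book supports the tight contact structure on $S^3$.
Suppose that the pseudo-Anosov representative of its monodromy has no fixed point in the interior of the fiber.
If $K$ has bridge index $3$, then $K$ has braid index $3$ or an essential Conway sphere.
\end{theorem}

For the proof, we realize the monodromy by a Reeb flow having $K$ as a closed orbit.
A holomorphic disc with boundary on a bridge sphere meets the cylinder $\R\times K$ at most three times.
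Stretching the neck turns such discs into a family of holomorphic planes.
Either these planes are the pages of a braid axis, or they degenerate and produce a Conway sphere.
Filling by discs goes back to Bedford--Gaveau, Gromov and Eliashberg \cite{E1}, and its use for Reeb flows to Hofer \cite{Ho}; see also Geiges and Zehmisch \cite{GZ2}.
The two kinds of planes are those in the finite energy foliations of Hofer, Wysocki and Zehnder \cite{HWZ2}.
Filtering holomorphic curves by their linking with an orbit is taken from Hutchings \cite{Hu}.
The new point is that the bridge index bounds this linking.

The paper is organized as follows.
Section \ref{sec:reeb} constructs the Reeb flow and collects the facts about holomorphic curves that we use.
In Section \ref{sec:spheres}, we modify a bridge sweepout so that each sphere can be filled by discs.
Section \ref{sec:curve} extracts a curve of index two from these discs.
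In Section \ref{sec:end}, we obtain the braid axis or the Conway sphere, and prove both theorems.

\section{The Reeb flow and its short orbits}\label{sec:reeb}

Until the proof of Theorem \ref{thm:main}, $K$ is a knot with bridge index $3$ as in Theorem \ref{thm:fpf}.
For a closed orbit $\gamma$ disjoint from $K$, its \textit{degree\/} is $\deg\gamma=\lk(\gamma,K)$.
We say that $\gamma$ is \textit{short\/} if $\deg\gamma\le 3$.
The Conley--Zehnder index $\CZ(\gamma)$ is taken in a global trivialization of the contact structure.
Thus $\CZ(\gamma)=\lfloor\rho\rfloor+\lceil\rho\rceil$, where $\rho$ is the rotation number of $\gamma$ in this trivialization.

\begin{lemma}\label{lem:reeb}
There is a nondegenerate contact form $\lambda$ on $S^3$, with $\xi=\ker\lambda$ tight, which satisfies the following.
\begin{itemize}
\item[(1)] $K$ is a closed orbit, and the Reeb field is positively transverse to the pages in $S^3\setminus K$.
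Near $K$ the flow is linear, with irrational rotation number $\theta>3$ relative to the Seifert framing.
\item[(2)] No closed orbit has degree $1$.
\item[(3)] If short orbits $\gamma$ and $\gamma'$ are freely homotopic in $S^3\setminus K$ and $\CZ(\gamma)\ge 1$, then $\CZ(\gamma')=\CZ(\gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Collapse the boundary of the fiber to a point $o$, and let $\varphi$ be the induced pseudo-Anosov map.
The fractional Dehn twist coefficient is positive by tightness \cite{HKM}, so it is $1/n$ for an integer $n\ge 2$ \cite{KR}.
Thus $\varphi$ rotates the prongs at $o$ through the angle $2\pi/n$.

We smooth $\varphi$ as in Cotton-Clay \cite{CC}.
Count $o$ among the singular points.
Around a singular point with $p$ prongs, there are polar coordinates $(r,\vartheta)$ with area form $r\,dr\wedge d\vartheta$
in which $\varphi$ is the time-one map of the Hamiltonian $cr^2\sin p\vartheta$, followed by a rotation through a multiple of $2\pi/p$.
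Replace this Hamiltonian by $f(r)\sin p\vartheta$, where $f=cr^2$ for $r\ge\epsilon$, and $f'>0$ wherever $f>0$.
At $o$, let $f$ vanish exactly on a small interval $[0,\epsilon']$.
At the other singular points, let $f=r^p$ near $0$, and use the same $f$ along each orbit.
Where $f>0$, the new Hamiltonian has no critical point and hence no closed trajectory.
We obtain a smooth area preserving map $\psi$.

If $\epsilon$ is small, a point of period $d\le 3$ for $\psi$ is either a regular periodic point of $\varphi$, which is nondegenerate,
or lies near a singular point $q$ with $\varphi^d(q)=q$.
Suppose $q\ne o$. Then $q$ has period exactly $d$, and $d\ge 2$.
Near $q$, the map $\psi^d$ is the time-$d$ map of the new Hamiltonian composed with a rotation which commutes with it.
So $q$ is its only fixed point there.
If the rotation is non-trivial, then $q$ is nondegenerate.
Otherwise, perturb $\operatorname{Im}(z^p)$ to $\operatorname{Im}(z^p-\delta z)$ near each point of the orbit of $q$, where $z=re^{i\vartheta}$.
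This replaces $q$ by $p-1$ nondegenerate saddles and creates no closed trajectory.
The resulting closed orbits are parallel in a solid torus, and they have the same rotation number.

The periodic points near $o$ lie in the disc $r\le\epsilon'$, on which $\psi$ is the rotation through $2\pi/n$.
Choose an irrational $\theta>\max\{n,3\}$.
Let the rotation angle decrease from $2\pi/n$ to $2\pi/\theta$ as $r$ decreases to $\epsilon'/2$, keep it constant further inside, and remove the disc $r<\epsilon'/4$.
The mapping torus of $\psi$ is now the exterior of $K$, and the suspension flow has slope $\theta$ on its boundary.

The area form induces a closed $2$-form on the exterior, which equals $d\eta$ because the second cohomology vanishes.
Let $\phi$ be the page angle and $\zeta$ the angle along $K$.
We can choose $\eta=a(r)\,d\zeta+b(r)\,d\phi$ near the boundary, where $a+\theta b$ is constant and $a>0$ by Stokes' theorem.
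For large $C$, the form $\eta+C\,d\phi$ is a contact form whose Reeb field directs the suspension flow.
Extend it over the solid torus, keeping $a+\theta b$ constant while the coefficient of $d\phi$ decreases to $0$.
The result is supported by the open book, so it is tight, and it satisfies (1) and (2).

A short orbit in the twisting region around $o$ runs once along $K$, since $1/n\le 1/2$.
Its rotation number relative to the Seifert framing of $K$ is its degree $d$.
Since $K$ has self-linking number $2g-1$, its global rotation number is $d-(2g-1)\le -2$.

Finally, multiply the form by a generic function which is close to $1$ and equal to $1$ near $K$.
This makes it nondegenerate and preserves (1) and (2).
The short orbits near $o$ are peripheral and have negative index.
The other short orbits persist with the same indices.
Distinct periodic orbits of a pseudo-Anosov map are not freely homotopic in the mapping torus, and interior orbits are not peripheral.
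So two distinct homotopic short orbits, one having positive index, come from the same singular orbit.
This proves (3).
\end{proof}

By (2), a short orbit is simple and has degree $2$ or $3$.

Since $\xi$ is tight, $(S^3,\lambda)$ bounds a star-shaped domain $W\subset\R^4$ \cite{E2}.
Put $\widehat W=W\cup([0,\infty)\times S^3)$.
Fix a generic cylindrical almost complex structure $J$ on $\R\times S^3$, and extend it generically over $W$.
Then somewhere injective curves in $\R\times S^3$ and in $\widehat W$ are regular \cite{D,W}.
By a \textit{curve\/} we mean a connected finite energy $J$-holomorphic curve of genus zero with exactly one positive end.
If this end is at a short orbit, then the curve is somewhere injective.
A plane asymptotic to $\gamma$ has index $\CZ(\gamma)-1$, and a cylinder from $\gamma$ to $\gamma'$ has index $\CZ(\gamma)-\CZ(\gamma')$.

\begin{lemma}\label{lem:chain}
Let $u$ be a curve in $\R\times S^3$, not a trivial cylinder, whose positive end is at a short orbit $\gamma$. Then one of the following holds.
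\begin{itemize}
\item[(1)] $u$ is a plane and $\CZ(\gamma)\ge 2$.
\item[(2)] $u$ is a cylinder whose negative end is at a short orbit $\gamma'$, and $\CZ(\gamma)>\CZ(\gamma')$.
If $\CZ(\gamma')\ge 1$, then $\deg\gamma=3$ and $\deg\gamma'=2$.
\end{itemize}
Also, if a short orbit $\gamma$ bounds a plane in $\widehat W$, then $\CZ(\gamma)\ge 1$.
\end{lemma}

\begin{proof}
The intersection number of $u$ with the holomorphic cylinder $\R\times K$ is non-negative.
It equals $\deg\gamma$ minus the sum of the linking numbers of $K$ with small loops around the negative punctures.
An end at an orbit disjoint from $K$ contributes its degree, which is at least $2$.
An end at the $j$-fold cover of $K$ contributes at least $\lceil j\theta\rceil\ge 4$, by the asymptotic winding bound \cite{HWZ1,Hu}.
Hence there is at most one negative end, and it is at a short orbit $\gamma'$ with $\deg\gamma'\le\deg\gamma$.

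The inequalities for $\CZ$ hold because the index is at least $1$ in $\R\times S^3$ and at least $0$ in $\widehat W$.
If $\deg\gamma'=\deg\gamma$, then $u$ misses $\R\times K$, so $\gamma$ and $\gamma'$ are homotopic in $S^3\setminus K$.
When $\CZ(\gamma')\ge 1$, this contradicts Lemma \ref{lem:reeb}(3).
\end{proof}

We use the compactness theorem of \cite{BEHWZ} for curves of genus zero.
By exactness, a limit building has no nodes, and each of its punctured spheres has exactly one positive end.
So Lemma \ref{lem:chain} shows that a limit of planes asymptotic to a short orbit is a chain of cylinders ending with a plane.
All orbits in this chain are short and have $\CZ\ge 1$.
Also, a somewhere injective component of a limit of embedded curves is embedded, since its singularities would persist \cite[Appendix E]{MS}.

The next lemma collects known consequences of intersection theory.

\begin{lemma}\label{lem:embedded}
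Let $u$ be an embedded plane or cylinder in $\R\times S^3$ whose ends are at distinct short orbits.
\begin{itemize}
\item[(1)] Suppose that $u$ has index $2$ and its orbits have odd $\CZ$.
Let $\M$ be the component of the moduli space containing $u$, divided by translations.
Then all curves in $\M$ are embedded.
If $\M$ is compact, their projections to $S^3$ are positively transverse to the Reeb field,
and they are the fibers of a fibration of the complement of the asymptotic orbits over $S^1$.
\item[(2)] Suppose that $u$ is a plane asymptotic to $\gamma$ with $\CZ(\gamma)=2$.
Let $u'$ be a plane asymptotic to $\gamma$ which is not a translate of $u$.
Then $u$ and $u'$ project to disjoint embedded open discs in $S^3\setminus\gamma$, positively transverse to the Reeb field.
These discs approach $\gamma$ along sections $v$ and $-v$ of $\xi|_\gamma$, where $v$ is nowhere tangent to the stable or unstable manifold of $\gamma$.
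\end{itemize}
\end{lemma}

\begin{proof}
Since the asymptotic orbits are simple and distinct, the adjunction formula \cite{Si} shows that any curve of the same topological type with the same ends is embedded.
The rest of (1) is \cite[Proposition 3.2]{CGHP} and its proof.

In (2), the same formula gives $u*u=0$ for Siefring's intersection number.
Since $H_2(S^3)=0$, we also have $u*u'=u'*u'=0$.
The assertions on the projections and on the opposite directions then follow from \cite{HWZ1} and \cite[Section 2]{Si}.
The section $v$ is an eigenfunction of the asymptotic operator with non-zero eigenvalue, and it has the same winding number as the stable and unstable lines.
The linearized flow always turns in the same direction relative to $v$.
So $v$ could cross those lines in only one direction, and hence does not meet them.
\end{proof}

\section{A family of spheres}\label{sec:spheres}

In this section, we use the bridge index.
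The difficulty is to simplify the characteristic foliations of the bridge spheres without creating new intersections with $K$.

\begin{lemma}\label{lem:spheres}
There is a smooth family of embedded balls $B_t\subset S^3$, $0\le t\le 1$, whose boundaries $S_t$ satisfy the following.
\begin{itemize}
\item[(1)] $B_0$ is disjoint from $K$, and the interior of $B_1$ contains $K$.
\item[(2)] $S_t\cap K$ is finite, and $|\lk(c,K)|\le 3$ for each simple closed curve $c\subset S_t\setminus K$.
\item[(3)] The characteristic foliation of $S_t$ has exactly two singular points.
Near them, $S_t$ is the disc $\{z=0\}$ in two fixed charts, disjoint from $K$, in which $\lambda=dz+\frac12(x\,dy-y\,dx)$.
\end{itemize}
\end{lemma}

We recall some results of Giroux \cite{G1,G2}; see also \cite[Chapter 4]{Ge}.
Since $\xi$ is tight, the characteristic foliation of a sphere has no closed leaf.
A sphere with isolated singular points is convex unless it has a \textit{retrograde connection\/}, that is, a leaf running from a negative singular point to a positive one.
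The dividing set of a convex sphere is connected.
Finally, suppose that an elliptic and a hyperbolic point of the same sign are joined by a separatrix.
The elimination lemma gives an isotopy, supported in any prescribed neighborhood of that separatrix, during which these two points merge and disappear and no other singular point is created.

Call a sphere $S$ \textit{good\/} if its singular points are isolated and there are disjoint discs $D_+,D_-\subset S\setminus K$ such that
$D_\pm$ contains all singular points of sign $\pm$, and the foliation points out of $D_+$ and into $D_-$.
A good sphere is convex.
So there is a contact form for $\xi$ whose restriction $\beta$ to $S$ satisfies $\pm d\beta>0$ on $D_\pm$.

\begin{proof}[Proof of Lemma \ref{lem:spheres}]
We first arrange that all spheres are good.

\begin{claim}\label{cl:good}
There is a family satisfying \textup{(1)} and \textup{(2)} in which every $S_t$ is good.
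\end{claim}

\begin{proof}[Proof of Claim \ref{cl:good}]
Start with the level spheres of a height function having three maxima on $K$, and perturb this family to be generic.
Each sphere meets $K$ transversely in at most six points, apart from one possible tangency, and the signs sum to zero.
So (1) and (2) hold.

Let $G_+$ be the union of the positive singular points and the separatrices entering them.
Let $G_-$ be the union of the negative singular points and the separatrices leaving them.
For all but finitely many $t$, there is no retrograde connection and $G_\pm$ misses $K$.
Then $G_\pm$ are trees, since the dividing set is connected.
Thin neighborhoods of these trees show that $S_t$ is good.

Let $t_0$ be one of the remaining times.
By genericity, all singular points of $S_{t_0}$ are nondegenerate, and there is exactly one separatrix $\ell$ which is a saddle connection or meets $K$.
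Either $\ell$ is a retrograde connection missing $K$, or it is an edge of $G_\pm$ meeting $K$ once.
Among the spheres near $S_{t_0}$, this defect persists on a hypersurface, and each side of the hypersurface is a connected set of good spheres.
We can cross the hypersurface by changing $S_{t_0}$ only in a small disc $\Delta$ around a point of $\ell$.
(If $\ell$ meets $K$, take this point between $K$ and the saddle.)
So we may assume that the spheres $S_t$ with $|t-t_0|\le\epsilon$ coincide outside $\Delta$, and are good for $t\ne t_0$.

Consider the trees $G_\pm$ of $S_{t_0+\epsilon}$.
Their edges join elliptic points to saddles, and each saddle has valence two.
Choose an elliptic root in each tree.
If a tree has an edge coming from $\ell$, take the elliptic end of this edge as the root.
Pair each other elliptic point with the adjacent saddle in the direction of the root.
The edges used for this pairing are disjoint from each other, from $\Delta$ and from $K$.
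Hence they are separatrices of every $S_t$ with $|t-t_0|\le\epsilon$, and they lie in $G_\pm$ at both ends of this interval.

Apply the elimination lemma along these edges.
Choose its support disjoint from $\Delta$ and $K$, and so thin that it meets the spheres $S_{t_0\pm\epsilon}$ only inside their discs $D_\pm$.
The same isotopy then applies to all $S_t$ with $|t-t_0|\le\epsilon$.
During the isotopy, the two end spheres remain good.
After it, every sphere of the interval has just two singular points, which are elliptic and disjoint from $K$, so it is good.
We have thus joined $S_{t_0-\epsilon}$ to $S_{t_0+\epsilon}$ through good spheres, without changing the intersections with $K$.
\end{proof}

The discs $D_\pm$ can be chosen to vary smoothly with $t$.
Indeed, a choice remains valid for nearby $t$, and two choices on the same sphere are related by sliding their boundaries along the leaves, within the union of the two discs.
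We now simplify the foliation on $D=D_+$.
The disc $D_-$ is treated in the same way after reversing its orientation.

There is a thin product neighborhood $D\times(-\delta,\delta)$, disjoint from $K$, on which $\xi=\ker(\beta+dz)$.
Let $Z$ be the Liouville field of $\beta$, and let $\chi(z)$ be a bump function, supported in $(-\delta,\delta)$ and non-increasing in $|z|$.
The contact vector field $\chi\,\partial_z+\chi' Z$ moves $D\times\{0\}$ for all time without leaving the neighborhood, because $Z$ points out of $D$.
So this neighborhood contains a copy of $(D\times\R,\ker(\beta+dz))$.

Choose polar coordinates on $D$ with $\beta=a\,d\vartheta$ near $\partial D$.
Then $a$ and $\partial a/\partial r$ are positive there.
Extend $a$ over $D$ so that $\partial a/\partial r>0$ for $r>0$ and $a$ is a constant multiple of $r^2$ near the center.
Put $\beta'=a\,d\vartheta$.
The forms $(1-s)\beta+s\beta'+dz$ are contact forms on $D\times\R$.
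Their Gray vector field is independent of $z$ and vanishes near $\partial D\times\R$, so it is complete.
It gives an isotopy of $D$ in $D\times\R$, fixed near $\partial D$, to a disc whose characteristic foliation is radial.
All choices can be made smoothly in $t$.

Now each $S_t$ has exactly two singular points, both radial and disjoint from $K$, and (1) and (2) still hold.
The characteristic foliation determines the germ of $\xi$ along a surface, also in families.
Hence a family of contactomorphisms, isotopic to the identity and supported away from $K$, carries the germs of $S_t$ at these two points to the fixed discs in (3).
\end{proof}

\section{A holomorphic curve of index two}\label{sec:curve}

The goal of this section is the following.

\begin{theorem}\label{thm:curve}
There is an embedded curve of index $2$ in $\R\times S^3$ whose positive end is at a short orbit $e$ with $\CZ(e)=3$.
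It is either a plane, or a cylinder whose negative end is at an orbit $e'$ with $\CZ(e')=1$.
In the latter case, $\deg e=3$ and $\deg e'=2$.
\end{theorem}

Choose an almost complex structure $J'$ on $(-\infty,0]\times S^3$, tamed by $d(e^s\lambda)$, as follows.
It agrees with $J$ for $s\le -2$ and along $(-\infty,0]\times K$.
For $s\ge -1$ it is cylindrical, and over the two charts of Lemma \ref{lem:spheres}(3) it is the standard integrable structure.
On $(-2,-1)\times(S^3\setminus K)$ it is generic.
For large $R$, let
\[
X_R=W\cup([0,R]\times S^3),
\]
with the almost complex structure given by the translate of $J'$ on $[R-2,R]\times S^3$ and by $J$ elsewhere.
This is an exact symplectic manifold with pseudoconvex boundary.
We regard $S_t$ as a sphere in $\partial X_R$.

We use the theorem on filling by holomorphic discs \cite{E1,Ho,GZ1,GS} in the following form.
The complement of the two singular points in $S_t$ is foliated by the boundaries of a unique one-parameter family of disjoint embedded holomorphic discs in $X_R$.
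These discs have Maslov index $2$, their interiors miss $\partial X_R$, and their boundaries cross each leaf of the characteristic foliation once, transversely.
Near its two ends, the family consists of the standard small discs over the two charts.
Together with the singular points, the discs form a $3$-ball $\Sigma_t$ with boundary $S_t$.
The discs are automatically regular and do not bubble, so $\Sigma_t$ varies continuously with $t$.
We call them \textit{filling discs\/}.

\begin{lemma}\label{lem:limit}
Let $R_k\to\infty$, and let $u_k$ be a filling disc in $X_{R_k}$ for $S_{t_k}$ which meets $X_{R_k/2}$.
Then a subsequence converges to a building whose top level is a disc with exactly one puncture.
This puncture is at a short orbit $\gamma$ with $\CZ(\gamma)\le 3$.
The lower levels form a chain of cylinders ending with a plane, and all their orbits are short with $1\le\CZ\le 3$.
Moreover, $\lk(\partial u_k,K)\ne 0$ for large $k$ whenever $\partial u_k$ misses $K$.
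\end{lemma}

\begin{proof}
We may assume that $t_k\to t$.
The boundaries of the $u_k$ stay away from the singular points, because the discs near those points are the standard small ones.
Each boundary bounds a disc in $S_{t_k}$.
So Stokes' theorem bounds the energy in terms of $\max_t\int_{S_t}|d\lambda|$.
There is no bubbling at the boundary, by pseudoconvexity and the fact that the boundary crosses each leaf once; see \cite{Ho,GZ2}.
Hence a subsequence converges to a building \cite{BEHWZ}.
By exactness, its top level is a single disc $v$ in $(-\infty,0]\times S^3$ with boundary on $S_t$.
It has at least one negative puncture, since $u_k$ meets $X_{R_k/2}$.

Only finitely many filling discs for a given sphere have boundaries meeting $K$.
Replacing $u_k$ by a very close one if necessary, we may assume that $\partial u_k$ misses $K$, without changing the limit.
Take a circle $c$ in the domain of $v$, close to the boundary, whose image misses the cylinder over $K$.
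For large $k$, positivity of intersections and Lemma \ref{lem:spheres}(2) give
\[
\lk(v(c),K)=\lk(u_k(c),K)\le \lk(\partial u_k,K)\le 3 .
\]
The count in the proof of Lemma \ref{lem:chain} now applies to the part of $v$ inside $c$.
It shows that $v$ has exactly one puncture, at a short orbit $\gamma$ with $2\le\deg\gamma\le\lk(\partial u_k,K)$.
This also proves the last assertion.

The filling discs for a fixed sphere have index $1$, and a plane asymptotic to $\gamma$ has index $\CZ(\gamma)-1$.
By additivity, $v$ has index $2-\CZ(\gamma)$.
When $t$ is allowed to vary, the index is $3-\CZ(\gamma)$.
The boundary of $v$ is embedded, and its interior misses $\{0\}\times S^3$, so its injective points are dense.
It passes through the region where $J'$ is generic.
Therefore $3-\CZ(\gamma)\ge 0$.
The statement on the lower levels follows from Lemma \ref{lem:chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
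Up to translation, there are only countably many index $1$ curves in $\R\times S^3$ with positive end at a short orbit.
Choose $x\in S^3$ which lies neither on their projections nor on a closed orbit.
Put $x_R=(R/2,x)\in X_R$.

\begin{claim}\label{cl:point}
For all large $R$, some filling disc passes through $x_R$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:point}]
Each curve on $S_0$ or $S_1$ has linking number $0$ with $K$.
By Lemma \ref{lem:limit}, the filling discs for these two spheres miss $X_{R/2}$ when $R$ is large.
By positivity of intersections, they also miss the cylinder over $K$.
So $\Sigma_0$ and $\Sigma_1$ lie in
\[
V=(R/2,R]\times(S^3\setminus K),
\]
and $H_3(V;\Z/2)=0$.

Suppose that no $\Sigma_t$ contains $x_R$.
Then the class of the cycle $B_t+\Sigma_t$ in $H_3(X_R\setminus\{x_R\};\Z/2)$ is independent of $t$.
For $t=0$, the cycle lies in $V$, so the class is zero.
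For $t=1$, the cycle $B_1+\Sigma_1+\partial X_R$ lies in $V$, so the class is $[\partial X_R]\ne 0$.
This is a contradiction.
\end{proof}

Apply Lemma \ref{lem:limit} to discs through $x_{R_k}$, where $R_k\to\infty$.
The limit has a component $u$ in $\R\times S^3$ whose projection contains $x$.
It is embedded, being somewhere injective and a limit of embedded curves.
By the choice of $x$, it is not a trivial cylinder, and its index is at least $2$.
Since all its orbits satisfy $1\le\CZ\le 3$, it is a plane with $\CZ=3$ or a cylinder from $\CZ=3$ to $\CZ=1$.
The degrees in the second case are given by Lemma \ref{lem:chain}.
\end{proof}

\section{Braid axis or Conway sphere}\label{sec:end}

Let $u$ be the curve of Theorem \ref{thm:curve}, and let $\M$ be as in Lemma \ref{lem:embedded}(1).
We distinguish two cases, according to whether $\M$ is compact.

\begin{lemma}\label{lem:compact}
If $\M$ is compact, then $K$ has braid index $3$.
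\end{lemma}

\begin{proof}
By Lemma \ref{lem:embedded}(1), the complement of the asymptotic orbits fibers over $S^1$.
Since $K$ is an orbit, it is positively transverse to the fibers.

Suppose that $u$ is a cylinder.
Then the fibers are open annuli, and the complement of $e\cup e'$ is $T^2\times\R$.
The knot $K$ meets each fiber in $\deg e-\deg e'=1$ point.
So it is a section, and it is isotopic into $T^2\times\{0\}$.
This torus bounds a solid torus on each side in $S^3$, which is impossible for a hyperbolic knot.

Hence $u$ is a plane, and the fibers are discs bounded by $e$.
Thus $K$ is a closed braid with axis $e$ and $\deg e\le 3$ strands.
Its braid index is at least its bridge index, so it equals $3$.
\end{proof}

\begin{lemma}\label{lem:planes}
If $\M$ is not compact, then there is an orbit $\gamma$ with $\deg\gamma=\CZ(\gamma)=2$
which bounds two planes as in Lemma \ref{lem:embedded}\textup{(2)}.
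\end{lemma}

\begin{proof}
Some sequence in $\M$ converges to a building with at least two non-trivial levels.
If $u$ were a cylinder, this would be a chain of at least two non-trivial cylinders, with all orbits having $\CZ\ge 1$.
By Lemma \ref{lem:chain}, each of them would run from degree $3$ to degree $2$, which is impossible.
So $u$ is a plane.
By the same lemma, the building consists of a cylinder from $e$ to an orbit $\gamma$ with $\deg\gamma=\CZ(\gamma)=2$, and a plane $w$ asymptotic to $\gamma$.
The plane $w$ is embedded, since the curves in $\M$ are.

Let $\mathcal N$ be the moduli space of planes in $\widehat W$ asymptotic to $\gamma$.
It is a $1$-manifold without boundary.
The sufficiently high translates of $w$ lie in the cylindrical end of $\widehat W$, and they form a properly embedded ray in $\mathcal N$.
So the component containing them is a line.
Take a sequence going to the other end of this line.
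A subsequence converges to a building with a non-trivial level in $\R\times S^3$.
All its orbits have $\CZ\ge 1$.
Since $\deg\gamma=2$, Lemma \ref{lem:chain} shows that the building is a single plane $w'$ in $\R\times S^3$.

The members of the subsequence eventually lie in the cylindrical end.
Index $1$ curves are isolated up to translation, so these members are higher and higher translates of $w'$.
As they do not lie on the first ray, $w'$ is not a translate of $w$.
\end{proof}

Let $P$ and $P'$ be the projections of these two planes.
Each meets $K$ positively and transversely in two points.
Hence $S=P\cup\gamma\cup P'$ is a Conway sphere.

\begin{lemma}\label{lem:essential}
The Conway sphere $S$ is essential.
\end{lemma}

\begin{proof}
Let $B$ be either of the balls bounded by $S$.
We first enlarge $B$ slightly so that it contains $\gamma$ in its interior.

The orbit $\gamma$ is positive hyperbolic.
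Choose coordinates $(x,y)$ on its normal discs such that $x\dot x>0$ for $x\ne 0$ and $y\dot y<0$ for $y\ne 0$.
By Lemma \ref{lem:embedded}(2), we may assume that near $\gamma$ the discs $P$ and $P'$ lie in the cone $L^{-1}<y/x<L$ for some $L$,
with $x>0$ on $P$ and $x<0$ on $P'$.
After exchanging $P$ and $P'$ and changing the signs of both coordinates if necessary, $B$ contains the quadrant $x<0<y$ near $\gamma$.
Then the flow leaves $B$ through $P$ and enters through $P'$.
For small $\epsilon$, add to $B$ the solid torus
\[
-L\epsilon\le x\le\epsilon,\qquad -\epsilon\le y\le L\epsilon .
\]
The new boundary is isotopic to $S$ relative to $K$.
It consists of two discs.
The flow leaves through one of them, made of parts of $P$ and of the face $x=\epsilon$.
It enters through the other, made of parts of $P'$ and of the face $y=-\epsilon$.
Along their common boundary, orbits touch the ball from outside.

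Remove a thin invariant neighborhood of $K$ from the enlarged ball, and call the result $N$.
Let $A\subset\partial N$ be the closed exit set, which is a disc with two holes.
For a finite covering $N'\to N$, let $A'$ be the preimage of $A$.
Let $(\widetilde N',\widetilde A')$ be the covering pair induced by the infinite cyclic covering of $S^3\setminus K$.
The following is a case of the Lefschetz formula for the Conley index \cite{MMM}.

\begin{claim}\label{cl:lef}
The space $H_*(\widetilde N',\widetilde A';\Q)$ is finite dimensional.
For a suitable generator $T$ of the covering group, the Lefschetz number $\Lambda_k(N')$ of $T^k$ on this space
is the sum of the indices of the fixed points of the $k$-th return map, over the closed orbits contained in $N'$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:lef}]
Let $F$ be the preimage in $N'$ of a generic page.
Follow the flow for one turn, and send each point whose orbit reaches $A'$ to the base point.
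This defines a continuous self-map $f$ of the finite complex $F/(F\cap A')$, which is constant near the base point.
The flow retracts the part of $\widetilde N'$ below a lift of $F$ onto this lift and the exit set.
Hence $H_*(\widetilde N',\widetilde A')$ is the direct limit of $H_*(F,F\cap A')$ under $f_*$, and $T$ acts as $f_*$.
Now apply the Lefschetz theorem to $f^k$.
\end{proof}

Suppose that the four-punctured sphere is compressible in $N$.
Then the tangle in $B$ is obtained from a rational tangle by tying local knots into its strands.
Let $N_0\subset N$ be the exterior of the rational tangle.

\begin{claim}\label{cl:product}
There is no non-trivial local knot, and $A\subset N$ is a homotopy equivalence.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:product}]
The group $\pi_1(N_0)$ is free on meridians $a$ and $b$ of the two strands, both of degree $1$.
The two holes of $A$ lie on different strands, since $K$ leaves the ball through both.
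On the pillowcase, the strands are parallel to two disjoint arcs of slope $0$, and an arc in $A$ joining the holes is isotopic to a straight segment.
This segment crosses the two arcs alternately.
Hence the image of $\pi_1(A)$ is generated by $a$ and $\omega b\omega^{-1}$, where
\[
\omega=b^{\pm1}a^{\pm1}\cdots b^{\pm1}a^{\pm1}
\]
is an alternating word of even length, possibly empty.

By Fox calculus, $H_*(\widetilde N_0,\widetilde A;\Q)$ is concentrated in degree $1$, with order
\[
\tau(t)=\left.\frac{\partial(\omega b\omega^{-1})}{\partial b}\right|_{a=b=t}
=t^{\deg \omega}+(1-t)\left.\frac{\partial \omega}{\partial b}\right|_{a=b=t},
\]
provided that $\tau\ne 0$.
Consider a letter $b^{\pm1}$ of $\omega$, and let $h$ be the exponent sum of the letters before it.
Then $h$ is even.
The letter $b$ contributes $t^h-t^{h+1}$ to $\tau$, and the letter $b^{-1}$ contributes $t^h-t^{h-1}$.
Since $\deg\omega$ is even, each term $t^j$ has sign $(-1)^j$, so nothing cancels.
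From one letter $b^{\pm1}$ to the next, and from the last one to $\deg\omega$, the number $h$ changes by $0$ or $\pm2$.
It rises by $2$ only after $b$, and it falls by $2$ only after $b^{-1}$.
Hence the exponents occurring in $\tau$ form an interval, which has more than one element unless $\omega$ is empty.
Thus the two extreme coefficients at either end of $\tau$ are non-zero and of opposite signs, unless $\omega$ is empty.
So the trace of $T$ on $H_1(\widetilde N_0,\widetilde A;\Q)$ is positive if $\omega$ is non-empty, and zero otherwise.

Since $K$ is prime, a non-trivial local knot is a copy of $K$.
It contributes the Alexander module of $K$ to $H_1(\widetilde N,\widetilde N_0;\Q)$.
The trace of $T$ on this module is $1$, because the return map of a page has no fixed point.

By the exact sequence of the triple, $-\Lambda_1(N)$ is the sum of these non-negative traces.
But $\Lambda_1(N)=0$ by Claim \ref{cl:lef} and Lemma \ref{lem:reeb}(2).
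Therefore $\omega$ is empty and there is no non-trivial local knot.
\end{proof}

It follows that $\Lambda_2(N')=0$ for every finite covering $N'$ of $N$.
We construct a covering for which this fails.
Let $y\in\pi_1(N)$ represent $\gamma$.
There are only finitely many closed orbits of degree $2$ in $N$, and free groups are conjugacy separable \cite[Chapter I]{LS}.
So there is a homomorphism $\kappa$ from $\pi_1(N)$ to a finite group $G$ with the following property:
if such an orbit is not homotopic to $\gamma$ in $N$, then its image is not conjugate to $\kappa(y)$.
Let $N'$ correspond to the preimage of the cyclic subgroup generated by $(\kappa(y),2)$ under
\[
(\kappa,\deg)\colon \pi_1(N)\to G\times\Z/(2|G|).
\]
An element of degree $2$ in this preimage has image $\kappa(y)$ in $G$.
Hence each closed orbit of degree $2$ in $N'$ projects to an orbit homotopic to $\gamma$, and $\gamma$ itself has a closed lift.
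By Lemma \ref{lem:reeb}(3), all these orbits have $\CZ=2$, so their fixed points have index $-1$.
There is no orbit of degree $1$.
Thus Claim \ref{cl:lef} gives $\Lambda_2(N')<0$, a contradiction.

We have shown that the four-punctured sphere is incompressible on each side.
\end{proof}

\begin{remark}
The bound $3$ on the degree is used in two ways.
It makes every building a chain of cylinders, and it forces the sphere $S$ to meet $K$ in only four points.
For larger bridge index, other buildings and spheres with more punctures can occur.
Our argument does not exclude them, so it does not settle the Krishna--Morton conjecture in general.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:fpf}]
If $\M$ is compact, then $K$ has braid index $3$ by Lemma \ref{lem:compact}.
Otherwise, $K$ has an essential Conway sphere by Lemmas \ref{lem:planes} and \ref{lem:essential}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
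Let $K$ be an L--space knot with bridge index $3$.
It is prime \cite{Kr}.
By Schubert \cite{Sc}, a prime satellite knot has bridge index at least $4$, and a torus knot with bridge index $3$ is a closed $3$-braid.
So we may assume that $K$ is hyperbolic.

The knot $K$ is fibered \cite{Gh,N1} and supports the tight contact structure \cite{He}.
Its genus $g$ is at least $3$, because the L--space knots of genus $1$ and $2$ are torus knots \cite{Gh,FRW}.
The group $\widehat{HFK}(K,g-1)$ has rank $1$ \cite{OS,HW}.
By Ni \cite{N2} and Ghiggini--Spano \cite{GhS}, if this group has rank $r$, then the monodromy is freely isotopic to a map with at most $r-1$ fixed points.
Interior fixed points of a pseudo-Anosov map persist under isotopy, so the pseudo-Anosov representative has none.
Finally, $K$ has no essential Conway sphere \cite{LMZ}.
Theorem \ref{thm:fpf} now shows that $K$ has braid index $3$.

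By Lee and Vafaee \cite{LV}, an L--space knot with braid index $3$ is the closure of a braid (\ref{eq:braid}).
Conversely, these closures are L--space knots \cite{V}.
They are closures of positive $3$-braids containing a full twist, so they have bridge index $3$ \cite[Theorem 1.3]{KM}.
\end{proof}

\end{document}
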